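\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathbf V}
\newcommand{\Ha}{\mathcal H^{n-1}}
\newcommand{\Hw}{H_{\partial\Omega}}
\newcommand{\nw}{n_{\partial\Omega}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}
\numberwithin{equation}{section}
\title{Well-posedness through topological changes for the Mullins-Sekerka problem with zero contact angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
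We prove that the Mullins-Sekerka flow in a smooth container in two or three dimensions is well-posed when one phase wets the wall completely. The contact angle is then zero and the contact line is the free boundary of an obstacle problem. We construct strong solutions without any assumption on the contact line and show that they are unique among varifold solutions which satisfy the energy inequality. Solutions continue when the interface hits the wall and when wetted regions appear, split, merge or vanish. The main tool is a differential inequality for the dissipation, which we derive directly for weak solutions.

We then show that thin wetting layers evolve globally in time. If the mean curvature of the wall is maximal only on a null set, they converge exponentially to an equilibrium which depends only on their volume. Changes of topology do occur along these solutions.
\end{abstract}

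\section{Introduction}

This article deals with the two-phase Mullins-Sekerka flow in a bounded domain $\Omega\subset\R^n$, $n=2,3$, with smooth boundary, in the case that one of the phases wets the wall $\partial\Omega$ completely.

Let $E(t)\subset\Omega$ be the non-wetting phase and let $\Gamma(t)$ be its boundary \emph{in $\R^n$}. Thus $\Gamma(t)$ consists of the interface $\Gamma(t)\cap\Omega$ and of the dry part $\Gamma(t)\cap\partial\Omega$ of the wall. We write $\nu$ and $\nw$ for the outer normals of $E(t)$ and $\Omega$, $V_\Gamma$ for the normal velocity, and $\llbracket\cdot\rrbracket$ for the jump in direction $\nu$. The mean curvatures $H_\Gamma$ and $\Hw$ are sums of principal curvatures and are positive for balls. The model is
\begin{subequations}\label{MS}
\begin{align}
V_{\Gamma(t)}&=\llbracket\nu\cdot\nabla\mu\rrbracket &&\text{on }\Gamma(t)\cap\Omega,\label{MSa}\\
\mu&=H_{\Gamma(t)} &&\text{on }\Gamma(t)\cap\Omega,\label{MSb}\\
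\Delta\mu&=0 &&\text{in }\Omega\setminus\Gamma(t),\label{MSc}\\
\nw\cdot\nabla\mu&=0 &&\text{on }\partial\Omega,\label{MSd}\\
\nu&=\nw &&\text{on }\overline{\Gamma(t)\cap\Omega}\cap\partial\Omega,\label{MSe}\\
\mu&\ge\Hw &&\text{on }\Gamma(t)\cap\partial\Omega,\label{MSf}
\end{align}
\end{subequations}
together with $E(0)=E_0$. By \eqref{MSe} the contact angle is zero, so that $\Gamma(t)$ is a closed $C^1$-hypersurface in $\overline\Omega$.

To explain \eqref{MSf}, recall that the capillary energy for the Young angle $\theta$ is $\Ha(\Gamma\cap\Omega)+\cos\theta\,\Ha(\Gamma\cap\partial\Omega)$. For $\theta=0$ this is the perimeter $P(E)$ in $\R^n$, and it does not jump when $\Gamma$ is lifted off the wall. Condition \eqref{MSf} is the Gibbs-Thomson law for these one-sided variations. Solutions satisfy
\[
\frac{d}{dt}|E(t)|=0,\qquad \frac d{dt}P(E(t))=-\int_\Omega|\nabla\mu|^2,
\]
and \eqref{MS} is the $H^{-1}$-gradient flow of $P$ under the constraint $E\subset\Omega$.

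Classical solutions for interfaces away from the wall are due to Chen, Hong and Yi \cite{CHY} and Escher and Simonett \cite{ES}. Abels, Rauchecker and Wilke \cite{ARW} proved local well-posedness for a ninety degree contact angle, as well as the stability of flat interfaces in a cylinder; see also \cite{GR}. Global weak solutions were constructed by Luckhaus and Sturzenhecker \cite{LS}, R\"oger \cite{Ro} and, for $0<\theta<\pi$, Hensel and Stinson \cite{HS}. Fischer, Hensel, Laux and Simon \cite{FHLS} proved weak-strong uniqueness as long as there is a smooth solution which stays away from the wall. In all these uniqueness results the interface keeps its topology. Obstacles have been treated for mean curvature flow \cite{ACN,MN}, where there is a comparison principle. To our knowledge there is no previous well-posedness result for \eqref{MS}, and no uniqueness theorem for the Mullins-Sekerka flow beyond the rupture of a layer.

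Our results are as follows.
\begin{itemize}\itemsep0pt
\item Every initial $C^1$-surface of finite dissipation, with an arbitrary contact set, has a strong solution, and all weak solutions coincide with it. It exists as long as the dissipation stays bounded and the closed surface $\Gamma(t)$ does not degenerate, whatever happens to the contact line (Theorem \ref{thm:wp}).
\item For thin wetting layers the solution is global (Theorem \ref{thm:global}). If $\Hw$ is maximal only on a null set, it converges exponentially to an equilibrium determined by the volume (Theorem \ref{thm:conv}).
\item Thin layers dry out away from the maxima of $\Hw$. In a prolate spheroid, a film which covers the whole wall breaks up into separate drops (Theorem \ref{thm:top} and Remark \ref{rem:top}).
\end{itemize}
We make no claim about the smoothness of the contact line, or about uniqueness after $\Gamma(t)$ has touched itself.

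The constraint prevents us from linearizing the problem and using maximal regularity as in \cite{ARW}. Instead we show that \emph{every} weak solution is regular. For gradient flows of convex functionals the dissipation $D$ is nonincreasing \cite{AGS}, and for smooth Mullins-Sekerka flows there are inequalities of the type $D'\le C(D+D^4)$, cf.\ \cite{AFJM,OSW}. We derive such an inequality from the energy inequality between two times, without differentiating the Gibbs-Thomson law. The solution has to be a graph only at these two times. The idea of using Allard's theorem to obtain graphs at times of bounded dissipation is taken from \cite{FHLS}.

\textbf{Outline of this paper.} Section 2 collects tools from geometric measure theory and defines weak solutions. Height functions and strong solutions are introduced in Section 3. Section 4 contains the estimate for the dissipation. Well-posedness is proved in Section 5, and thin layers are studied in Section 6. The appendices contain two elliptic lemmas and the construction of weak solutions.

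\section{Preliminaries and Weak Solutions}

\subsection{Notation}
We equip $H^1(\Omega)$ with the norm given by $\|\zeta\|_{H^1}^2=\|\nabla\zeta\|_2^2+(|\Omega|^{-1}\int_\Omega\zeta)^2$. For $E,G\subset\Omega$ let
\[
d(E,G):=\sup\Big\{\int_\Omega(\chi_E-\chi_G)\zeta:\ \|\zeta\|_{H^1}\le1\Big\}.
\]
If $|E|=|G|$, then $d(E,G)=\|\nabla\varphi\|_2$, where $-\Delta\varphi=\chi_E-\chi_G$ with homogeneous Neumann condition. Since $H^1\hookrightarrow L_6$, we have $d(E,G)\le C|E\triangle G|^{5/6}$. For sets of bounded perimeter, convergence in $d$ and in $L_1$ are equivalent.

Sets are identified up to null sets. We call $E\subset\Omega$ \emph{regular} if $0<|E|<|\Omega|$ and $E$ is an open set with $C^1$-boundary in $\R^n$. The weight of a varifold $\V$ is $\|\V\|$, and its first variation is $\delta\V$. All varifolds have dimension $n-1$.

\subsection{Two Regularity Theorems}
\begin{theorem}[Allard]\label{thm:allard}
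Let $\V_j$ be integral varifolds in $\R^n$ with bounded mass and support in $\overline\Omega$, such that $|\delta\V_j(B)|\le C\|B\|_{L_{4/3}(\|\V_j\|)}$ for all $B\in C^1(\R^n;\R^n)$. Then a subsequence converges to an integral varifold. If $\|\V_j\|\rightharpoonup\Ha\llcorner\partial E$ for a regular set $E$, then for large $j$ the varifold $\V_j$ is a closed $C^1$-hypersurface of multiplicity one, and these hypersurfaces converge to $\partial E$ in $C^1$.
\end{theorem}
See \cite[17.7, 24.2, 42.7]{Si}. The curvatures are bounded in $L_4$ and $4>n-1$. Hence the supports converge by the monotonicity formula, and the regularity theorem gives uniform $C^{1,\alpha}$-bounds in balls of a fixed small radius.

\begin{theorem}[Tamanini \cite{Ta}]\label{thm:tam}
Let $C,\alpha>0$. Suppose that $G_j\subset\Omega$ satisfy $P(G_j)\le P(G)+Cr^{n-1+\alpha}$ whenever $G\subset\R^n$ and $G\triangle G_j$ is contained in a ball of radius $r\le1$. If $G_j\to E$ in $L_1$ and $E$ is regular, then $G_j$ is regular for large $j$ and $\partial G_j\to\partial E$ in $C^1$.
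\end{theorem}

\subsection{Dissipation and Weak Solutions}
\begin{definition}
Let $E\subset\Omega$ have finite perimeter, $\omega\in H^1(\Omega)$, and let $\V$ be an integral varifold supported in $\overline\Omega$ with $\|\V\|\ge\Ha\llcorner\partial^*E$. We call $(E,\V,\omega)$ a Gibbs-Thomson triple if
\begin{equation}\label{GT}
\delta\V(B)\ge\int_E\div(\omega B)\quad\text{for all }B\in C^1(\R^n;\R^n)\text{ with }B\cdot\nw\le0\text{ on }\partial\Omega.
\end{equation}
The dissipation $\D(E,e)\in[0,\infty]$ is the infimum of $\|\nabla\omega\|_2^2$ over all such triples in which $\V$ has mass $e$. We set $\D(E):=\D(E,P(E))$ and
\[
\M:=\{E\text{ regular}:\ \D(E)<\infty\}.
\]
\end{definition}
If $e=P(E)$, then $\V$ is $\partial^*E$ with multiplicity one, and we call $\omega$ a \emph{potential} of $E$. The class $\M$ is our phase space. It contains every regular set with $C^3$-boundary, since a Lipschitz extension of the mean curvature is a potential. See also Remark \ref{rem:data}. The next lemma is proved in Appendix \ref{app:ell}.

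\begin{lemma}\label{lem:fv}
Let $(E,\V,\omega)$ be a Gibbs-Thomson triple with $\|\V\|(\R^n)+\|\omega\|_{H^1}\le N$. Then $\omega$ has a trace in $L_4(\|\V\|)$ of norm at most $C(N)$, and there is a function $q$ with $0\le q\le|\omega|+C(\Omega)$ such that
\[
\delta\V(B)=\int_{\partial^*E}\omega\,B\cdot\nu\,d\Ha-\int_{\partial\Omega}q\,B\cdot\nw\,d\|\V\|\quad\text{for all }B\in C^1(\R^n;\R^n).
\]
\end{lemma}

\begin{lemma}\label{lem:comp}
Let $E_j\to E$ in $L_1$ with $0<|E|<|\Omega|$, let $e_j\to e$ and $\sup_j\D(E_j,e_j)<\infty$.
\begin{enumerate}\itemsep0pt
\item We have $\D(E,e)\le\liminf\D(E_j,e_j)$, and the infimum defining $\D(E,e)$ is attained.
\item If $E$ is regular and $e\le P(E)$, then $E_j\in\M$ and $e_j=P(E_j)$ for large $j$, and $\partial E_j\to\partial E$ in $C^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take almost optimal triples $(E_j,\V_j,\omega_j)$ and $B\in C_c^\infty(\Omega;\R^n)$ with $\int_E\div B=1$. Testing \eqref{GT} with $\pm B$ bounds the mean value of $\omega_j$. By Lemma \ref{lem:fv} and Theorem \ref{thm:allard}, along a subsequence $\omega_j\rightharpoonup\omega$ in $H^1$ and $\V_j\to\V$, where $\V$ is integral and has mass $e$. All conditions pass to the limit, which proves the first statement.

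In the second case $\|\V\|=\Ha\llcorner\partial E$ for every such limit. So for large $j$ the varifolds $\V_j$ are $C^1$-hypersurfaces $\Gamma_j$ converging to $\partial E$. The function $\chi_{E_j}$ is locally constant on $\R^n\setminus\Gamma_j$ and close to $\chi_E$ in $L_1$. Hence $E_j$ is regular with boundary $\Gamma_j$.
\end{proof}

\begin{definition}
A weak solution of \eqref{MS} on $[0,T)$ with initial value $E_0$ consists of sets $E(t)\subset\Omega$, a function $\mu$ with $\nabla\mu\in L_2((0,T)\times\Omega)$, and a nonincreasing function $e\ge0$, such that $E(0)=E_0$, $e(0)=P(E_0)$ and, with $D(t):=\D(E(t),e(t))$,
\begin{gather}
\int_\Omega(\chi_{E(t')}-\chi_{E(t)})\zeta=-\int_t^{t'}\!\!\int_\Omega\nabla\mu\cdot\nabla\zeta,\label{W1}\\
e(t')+\frac12\int_t^{t'}\big(\|\nabla\mu\|_2^2+D\big)\le e(t),\label{W2}
\end{gather}
for all $0\le t<t'<T$ and $\zeta\in H^1(\Omega)$.
\end{definition}
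This is a zero-angle version of the De Giorgi type solutions of \cite{HS}, with the energy inequality required between any two times. Higher multiplicities and hidden sheets are allowed, and the potential in the Gibbs-Thomson law need not be $\mu$. The volume is conserved and
\begin{equation}\label{hoelder}
d(E(t),E(t'))\le\int_t^{t'}\|\nabla\mu\|_2\le\sqrt{2e(t)(t'-t)}.
\end{equation}
Moreover $e(t)\ge P(E(t))$ whenever $D(t)<\infty$. Taking limits from the right, this holds for all $t$. The following result is proved in Appendix \ref{app:weak}.

\begin{proposition}\label{prop:weak}
Let $E_0\subset\Omega$ have finite perimeter and $0<|E_0|<|\Omega|$. Then there is a weak solution on $[0,\infty)$ with initial value $E_0$. If $(E^j,\mu^j,e^j)$ are weak solutions on $[0,\infty)$ with $E^j(0)\to E_0$ in $L_1$ and $e^j(0)\to P(E_0)$, then a subsequence converges to a weak solution with initial value $E_0$, in the sense that $E^j\to E$ locally uniformly in $d$ and $e^j\to e$ at the points of continuity of $e$.
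\end{proposition}

\section{Reduction to a Fixed Reference Surface}

We parametrize the whole closed surface $\Gamma(t)$, so that the contact line does not enter the parametrization. The coordinates are chosen such that the volume is an affine function of the height.

A \emph{chart} consists of a closed smooth Riemannian manifold $\Sigma$ of dimension $n-1$, not necessarily connected, smooth functions $z_-<z_+$ on $\Sigma$ with $z_+>0$, and a smooth volume preserving embedding
\[
X:Z:=\{(x,z):x\in\Sigma,\ z_-(x)\le z\le z_+(x)\}\to\R^n.
\]
We require that $X(x,z)$ lies in $\Omega$, on $\partial\Omega$, or outside $\overline\Omega$ according as $z>0$, $z=0$ or $z<0$, and that $X(\{z=z_+\})$ bounds an open set $E_c\subset\Omega\setminus X(Z)$. For continuous $u\ge0$ with $z_-<u<z_+$ we put
\[
E_u:=E_c\cup X(\{u<z\le z_+\}),\qquad\chi_u:=\chi_{E_u}.
\]
The dry part of the wall corresponds to $\{u=0\}$. We write $\zeta(x,z)$ for $\zeta(X(x,z))$ and $\zeta|_u$ for the trace $\zeta(\cdot,u(\cdot))$.

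\begin{lemma}
Every regular set $E$ is of the form $E_u$ with $u\in C^1(\Sigma)$ in some chart.
\end{lemma}
\begin{proof}
Take a smooth vector field which points strictly into $E$ along $\partial E$. Short segments of its flow lines foliate a neighbourhood of $\partial E$. Since $\nu=\nw$ on $\partial E\cap\partial\Omega$, we may shrink this neighbourhood so that the field points strictly into $\Omega$ on the part of $\partial\Omega$ inside it. Then each segment meets $\partial\Omega$ at most once, and transversally.

Let $\Sigma$ be a smooth hypersurface which is $C^1$-close to $\partial E$, and let $J(x,s)$ be the Jacobian of the flow coordinates based on $\Sigma$. The variable $z'=\int_0^sJ$ gives a volume preserving embedding of $\Sigma\times[-3a,3a]$, with $a>0$ independent of $\Sigma$. If $\Sigma$ is close enough, $\partial E$ is a $C^1$-graph inside $\{|z'|<a\}$. For $|z'|<3a$ the set $\Omega$ is given by $z'>\psi_0(x)$, where $\psi_0:\Sigma\to[-3a,a)$ is continuous, and smooth on $\{\psi_0>-3a\}$. Let $\beta$ be smooth and nondecreasing, constant on $(-\infty,-2a]$ and equal to the identity on $[-3a/2,\infty)$. Then $z:=z'-\beta(\psi_0)$ and $z_\pm:=\pm a-\beta(\psi_0)$ define the chart.
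\end{proof}

For $L\ge1$ we consider the convex set
\[
K=K_L:=\{u\in W^1_\infty(\Sigma):\ u\ge0,\ |\nabla u|\le L,\ z_-+1/L\le u\le z_+-1/L\}.
\]
For $u,v\in K$ we have
\begin{equation}\label{graph}
\int_\Omega(\chi_u-\chi_v)\zeta=\int_\Sigma\int_u^v\zeta\,dz,\qquad P(E_u)=\int_\Sigma F(x,u,\nabla u),
\end{equation}
where $F(x,z,p)$ is the length of the covector $dz-p$ in the metric induced by $X$. The function $F$ is smooth and $F_{pp}$ is positive definite. The mean curvature of $\partial E_u$ is
\[
H[u]:=\div_\Sigma F_p(x,u,\nabla u)-F_z(x,u,\nabla u).
\]

\begin{lemma}\label{lem:obst}
Let $u\in K\cap C^1(\Sigma)$. Then $\omega\in H^1(\Omega)$ is a potential of $E_u$ if and only if $u\in W^2_4(\Sigma)$ and
\begin{equation}\label{obst}
q:=\omega|_u-H[u]\ge0,\qquad qu=0\qquad\text{a.e.\ on }\Sigma.
\end{equation}
In this case $H[u]=\Hw$ a.e.\ on $\{u=0\}$. The $W^2_4$-norm of $u$ stays bounded if $\omega$ stays bounded in $H^1$ and $u$ stays in a compact subset of $C^1$.
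\end{lemma}
\begin{proof}
If $\omega$ is a potential, Lemma \ref{lem:fv} shows that $H[u]=\omega|_u-q\in L_4$ in the weak sense, where $q\ge0$ vanishes on $\{u>0\}$. Difference quotients give $u\in W^2_2$. The $L_4$-theory for equations with continuous coefficients \cite[9.11, 9.16]{GT} gives $u\in W^2_4$ and the bound. Conversely, \eqref{obst} implies \eqref{GT}, because $\nu=\nw$ on $\{u=0\}$. Finally, $\nabla u$ and $\nabla^2u$ vanish a.e.\ on $\{u=0\}$.
\end{proof}

\begin{definition}
A strong solution on $J=[t_0,t_1)$ consists of sets $E(t)\in\M$ and a function $\mu\in L_{\infty,\mathrm{loc}}(J;H^1(\Omega))$ with the following property. Every time has a neighbourhood $I$ in $J$ and a chart in which $E(t)=E_{u(t)}$, where
\begin{equation}\label{class}
u\in C(I;C^1(\Sigma))\cap L_\infty(I;W^2_4(\Sigma))\cap H^1(I;H^1(\Sigma)),
\end{equation}
and for almost every $t\in I$ the function $\mu(t)$ is a potential of $E(t)$ and
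\begin{equation}\label{kin}
\int_\Omega\nabla\mu\cdot\nabla\zeta=\int_\Sigma\partial_tu\ \zeta|_u\qquad\text{for all }\zeta\in H^1(\Omega).
\end{equation}
\end{definition}
Equation \eqref{kin} is the weak form of \eqref{MSa}, \eqref{MSc} and \eqref{MSd}. Conditions \eqref{MSb} and \eqref{MSf} hold almost everywhere by Lemma \ref{lem:obst}, and \eqref{MSe} holds everywhere. Since $\partial_tu=0$ a.e.\ on $\{u=0\}$,
\[
\frac d{dt}P(E_u)=-\int_\Sigma H[u]\,\partial_tu=-\int_\Sigma\mu|_u\,\partial_tu=-\|\nabla\mu\|_2^2.
\]
As $\D(E(t))\le\|\nabla\mu(t)\|_2^2$ a.e., every strong solution is a weak solution with $e(t)=P(E(t))$.

\section{Estimates for the Dissipation}

In this section a chart and $L$ are fixed, and $c,C>0$ depend only on these and on $\Omega$. For $u,v\in K$ we write $\delta:=v-u$ and $d:=d(E_u,E_v)$.

\subsection{Interpolation and Potential Estimates}
\begin{lemma}\label{lem:int}
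We have $d\le C\|\delta\|_2$ and
\begin{equation}\label{int}
\begin{gathered}
\|\delta\|_2\le Cd^{2/3}\|\delta\|_{H^1}^{1/3},\qquad\|\delta\|_4^2\le Cd^{2/3}\|\delta\|_{H^1}^{4/3},\\
\|\delta\|_3^3\le\|\delta\|_2\|\delta\|_4^2\le Cd^{4/3}\|\delta\|_{H^1}^{5/3}.
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
The upper bound for $d$ follows from \eqref{graph} and the Sobolev embedding on each fibre $\{x=\mathrm{const}\}$. Let $\delta\ne0$, let $I(x)$ be the interval between $u(x)$ and $v(x)$, and put
\[
\ell:=\frac{\|\delta\|_2}{L\|\delta\|_{H^1}},\qquad\zeta(x,z):=\delta(x)\big(1-\ell^{-1}\dist(z,I(x))\big)_+ .
\]
Since $\ell\le1/L$, we can extend $\zeta$ by zero. Using $|\nabla\delta|\le2L$ we obtain
\[
\|\zeta\|_{H^1}^2\le C\int_\Sigma(|\delta|+\ell)|\nabla\delta|^2+C\ell^{-1}\int_\Sigma\delta^2\le C\|\delta\|_2\|\delta\|_{H^1}.
\]
By \eqref{graph}, $\|\delta\|_2^2=\int(\chi_u-\chi_v)\zeta\le d\,\|\zeta\|_{H^1}$. This is the first inequality in \eqref{int}. The others follow from H\"older's inequality and from $\|\delta\|_4^2\le C\|\delta\|_2\|\delta\|_{H^1}$, which holds since $\dim\Sigma\le2$.
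\end{proof}

For $\zeta\in H^1(\Omega)$ let $[\zeta]\in[0,\infty]$ be the $L_2(\Sigma)$-norm of the function
\[
x\mapsto\operatorname{ess\,sup}\big\{|\partial_z\zeta(x,z)|:\ z>0,\ z_-+1/L<z<z_+-1/L\big\}.
\]
The sublevel sets of this seminorm are convex and closed in $H^1(\Omega)$. The remainder
\[
R(\zeta):=\int_\Sigma\int_u^v(\zeta-\zeta|_u)\,dz
\]
is linear in $\zeta$, and integration along the fibres gives
\begin{equation}\label{R}
|R(\zeta)|\le C\|\nabla\zeta\|_2\|\delta\|_3^{3/2},\qquad|R(\zeta)|\le[\zeta]\,\|\delta\|_4^2 .
\end{equation}
For $f\in L_2(\Sigma)$ with mean value zero, let $S_uf\in H^1(\Omega)$ be the solution with mean value zero of $\int_\Omega\nabla S_uf\cdot\nabla\zeta=\int_\Sigma f\,\zeta|_u$ for all $\zeta\in H^1(\Omega)$. The next estimate is uniform in the distance of the graph from the wall. It is proved in Appendix \ref{app:ell}.

\begin{lemma}\label{lem:pot}
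For all $u\in K$ we have $[S_uf]\le C\|f\|_2$.
\end{lemma}

\subsection{Lower Bounds for the Perimeter}
\begin{lemma}\label{lem:basic}
Let $u\in K\cap C^1$, let $\omega$ be a potential of $E_u$, and let $q$ be as in \eqref{obst}. For all $v\in K$,
\begin{align}
P(E_v)-P(E_u)-\int_\Omega(\chi_v-\chi_u)\omega&\ge c\|\delta\|_{H^1}^2-C\|\delta\|_2^2+\int_\Sigma qv+R(\omega)\label{basic}\\
&\ge-C\big(\|\nabla\omega\|_2^{12/7}d^{8/7}+d^2\big).\label{crude}
\end{align}
\end{lemma}
\begin{proof}
Since $F_{pp}$ is positive definite, Taylor's formula gives
\[
P(E_v)-P(E_u)\ge-\int_\Sigma H[u]\delta+c\|\delta\|_{H^1}^2-C\|\delta\|_2^2 .
\]
By \eqref{obst} and \eqref{graph},
\[
-\int_\Sigma H[u]\delta=\int_\Sigma qv-\int_\Sigma\omega|_u\,\delta=\int_\Sigma qv+\int_\Omega(\chi_v-\chi_u)\omega+R(\omega).
\]
This proves \eqref{basic}. By \eqref{R} and \eqref{int}, $|R(\omega)|\le C\|\nabla\omega\|_2\,d^{2/3}\|\delta\|_{H^1}^{5/6}$ and $\|\delta\|_2^2\le Cd^{4/3}\|\delta\|_{H^1}^{2/3}$. Young's inequality yields \eqref{crude}.
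\end{proof}

We also need a qualitative version of \eqref{crude} for sets which are not graphs. The proof uses the selection principle of \cite{CL,AFM}.

\begin{lemma}\label{lem:frechet}
Let $E\in\M$ and $\sigma>\D(E)^{1/2}$. Then $P(G)\ge P(E)-\sigma d(G,E)$ for all $G\subset\Omega$ with $|G|=|E|$ which are sufficiently close to $E$ in $L_1$.
\end{lemma}
\begin{proof}
Let $\omega$ be an optimal potential of $E$, let $\vartheta:=\sigma-\|\nabla\omega\|_2$, and put
\[
\mathcal I(G):=P(G)-\int_G\omega+\vartheta\,d(G,E).
\]
It suffices to show $\mathcal I(G)\ge\mathcal I(E)$ for all $G\subset\Omega$ near $E$, of any volume. Suppose that $G_j\to E$ in $L_1$ and $\mathcal I(G_j)<\mathcal I(E)$.

Write $E=E_u$ in a chart. Extend the normal of $E$ constantly along the fibres and cut it off. Since $u\in W^2_4$, this gives a field $\xi\in W^1_4(\R^n;\R^n)$ with $|\xi|\le1$. Then $P(G)\ge\int_G\div\xi$, with equality for $G=E$. With $g:=1+|\div\xi|+|\omega|\in L_4(\Omega)$ and $b(G):=\int_{G\triangle E}g$ we get $\mathcal I(G)\ge\mathcal I(E)-b(G)$.

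Let $F_j$ minimize $\mathcal I(G)+2(b(G)-b(G_j))_+$ among the subsets of $\Omega$. Comparison with $G_j$ gives
\[
\mathcal I(F_j)+2(b(F_j)-b(G_j))_+<\mathcal I(E)\le\mathcal I(F_j)+b(F_j).
\]
Hence $\mathcal I(F_j)<\mathcal I(E)$ and $b(F_j)\le2b(G_j)\to0$. Let $G\subset\R^n$ differ from $F_j$ only in a ball of radius $r\le1$. By minimality and H\"older's inequality, $P(F_j)\le P(G\cap\Omega)+Cr^{3n/4}$. Using a smooth extension of $\nw$ of length at most one, we also have
\[
P(G\cap\Omega)-P(G)\le P(\Omega)-P(G\cup\Omega)\le C|G\setminus\Omega|\le Cr^n.
\]
Since $3n/4>n-1$, Theorem \ref{thm:tam} shows that $F_j=E_{v_j}$ with $v_j\to u$ in $C^1$. Now \eqref{crude} gives $\mathcal I(F_j)\ge\mathcal I(E)$ for large $j$, a contradiction.
\end{proof}

\subsection{The Two-Time Estimate}
The following estimate is the key step. Nothing is assumed about the shape of the solution between the two times.

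\begin{theorem}\label{thm:key}
Consider a weak solution and two times $t<t+s$ such that
\[
E(t)=E_u,\quad E(t+s)=E_v,\quad e(t)=P(E_u),\quad e(t+s)=P(E_v),\quad D(t)<\infty,
\]
with $u,v\in K\cap C^1$. Let $\omega$ be an optimal potential of $E(t)$. Let $\bar D$ and $\nabla\bar\mu$ be the averages of $D$ and $\nabla\mu$ over $(t,t+s)$, and put $Q:=\|\nabla\bar\mu\|_2^2$. Then $Q\le C(1+D(t))^2$ and
\begin{equation}\label{key}
\bar D-D(t)+\frac12\|\nabla(\omega-\bar\mu)\|_2^2+cs\Big\|\frac{v-u}s\Big\|_{H^1}^2\le Cs\,(Q+Q^4).
\end{equation}
\end{theorem}
\begin{proof}
By \eqref{W1},
\begin{equation}\label{mubar}
\int_\Omega(\chi_u-\chi_v)\zeta=s\int_\Omega\nabla\bar\mu\cdot\nabla\zeta,
\end{equation}
so that $d=s\sqrt Q$. By \eqref{W2} and Jensen's inequality,
\begin{equation}\label{en}
\frac s2(\bar D+Q)\le P(E_u)-P(E_v).
\end{equation}
With \eqref{crude} we find $\frac12d\sqrt Q\le D(t)^{1/2}d+C(D(t)^{6/7}d^{8/7}+d^2)$. Since $d\le C$, the bound for $Q$ follows.

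Next we insert \eqref{basic} into \eqref{en}, use \eqref{mubar} with $\zeta=\omega$, and write
\[
2\int_\Omega\nabla\bar\mu\cdot\nabla\omega=Q+D(t)-\|\nabla(\omega-\bar\mu)\|_2^2 .
\]
The terms containing $Q$ cancel, and we obtain
\begin{equation}\label{step}
\frac s2\big(\bar D-D(t)+\|\nabla(\omega-\bar\mu)\|_2^2\big)+c\|\delta\|_{H^1}^2\le C\|\delta\|_2^2+|R(\omega)|.
\end{equation}
We have no bound for $[\omega]$, but there is one for $[\bar\mu]$. Indeed, $f:=\delta/s$ has mean value zero, and by \eqref{mubar} and \eqref{graph} we have $\bar\mu=\int_0^1S_{u+\theta\delta}f\,d\theta$ up to a constant. Lemma \ref{lem:pot} gives $[\bar\mu]\le C\|f\|_2$. We apply the first bound in \eqref{R} to $\omega-\bar\mu$ and the second to $\bar\mu$:
\begin{align*}
|R(\omega)|&\le Cs^{3/2}\|\nabla(\omega-\bar\mu)\|_2\|f\|_3^{3/2}+Cs^2\|f\|_2\|f\|_4^2\\
&\le\frac s4\|\nabla(\omega-\bar\mu)\|_2^2+Cs^2\|f\|_2\|f\|_4^2 .
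\end{align*}
By \eqref{int}, $\|f\|_2\|f\|_4^2\le CQ^{2/3}\|f\|_{H^1}^{5/3}$ and $\|f\|_2^2\le CQ^{2/3}\|f\|_{H^1}^{2/3}$. Now \eqref{key} follows from \eqref{step} and Young's inequality.
\end{proof}

\section{Nonlinear Well-Posedness}

We first show that weak solutions are regular near any regular set.

\begin{proposition}\label{prop:reg}
Let $E_*=E_{u_*}$ be a regular set, given in some chart, and let $\Lambda>0$. There are $\varepsilon,T,C_1>0$ with the following property. Suppose that a weak solution satisfies
\[
D(t_0)\le\Lambda,\qquad d(E(t_0),E_*)\le\varepsilon,\qquad e(t_0)\le P(E_*)+\varepsilon .
\]
Then on $[t_0,t_0+T)$, as far as it is defined, it is a strong solution in the given chart, after adding a function of time to $\mu$. On this interval $e(t)=P(E(t))$, the function $D$ is right-continuous and equals $\|\nabla\mu\|_2^2$ almost everywhere, and
\begin{equation}\label{Dbound}
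D(t)\le D(t_0)+2C_1(t-t_0)\le\Lambda+1 .
\end{equation}
\end{proposition}
\begin{proof}
Let $t_0=0$. Choose $L$ so large that $K$ contains all $u\ge0$ which are $C^1$-close to $u_*$. By Lemma \ref{lem:comp} there is $\varepsilon>0$ such that
\begin{equation}\label{good}
\left.\begin{gathered}\D(E,e)\le\Lambda+2,\quad e\le P(E_*)+\varepsilon,\\ d(E,E_*)\le2\varepsilon\end{gathered}\right\}
\ \Longrightarrow\
\left\{\begin{gathered}E=E_u\in\M,\quad u\in K\cap C^1,\\ e=P(E).\end{gathered}\right.
\end{equation}
By \eqref{hoelder} we can choose $T$ such that $d(E(t),E_*)\le2\varepsilon$ on $[0,T]$. Let
\[
\mathcal G:=\{t\in[0,T]:D(t)\le\Lambda+2\},\qquad t_*:=\sup\mathcal G .
\]
By \eqref{good} and Theorem \ref{thm:key} there is $C_1$, depending only on $\Lambda$, $L$ and the chart, such that
\begin{equation}\label{avg}
\frac1{b-t}\int_t^bD\le D(t)+C_1(b-t)\qquad\text{for all }t<b\text{ in }\mathcal G .
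\end{equation}
We decrease $T$ so that $2C_1T\le1$. We may assume that the solution is defined on $[0,T]$.

\emph{Step 1: \eqref{Dbound} holds for almost all $t\in(0,t_*)$.} Put $f(t):=D(t)-2C_1t$. Then $f>\Lambda+1$ outside $\mathcal G$. Fix $b\in\mathcal G$ with $b>0$, and let $g(t)$ be the average of $f$ over $(t,b)$. The function $g$ is locally absolutely continuous on $[0,b)$, and $(b-t)g'=g-f$. By \eqref{avg}, $g\le f$ on $\mathcal G\cap[0,b)$. Hence $g'\le0$ almost everywhere on $\{g<\Lambda+1\}$. Since $g(0)\le D(0)\le\Lambda$, we conclude that
\begin{equation}\label{avg2}
\frac1{b-t}\int_t^bf\le D(0)\qquad\text{for all }0\le t<b .
\end{equation}
By continuity this holds for all $b\in\overline{\mathcal G}$. A component of $(0,t_*)\setminus\overline{\mathcal G}$ would violate \eqref{avg2}. So $\overline{\mathcal G}=[0,t_*]$, and \eqref{avg2} gives $f\le D(0)$ almost everywhere on $(0,t_*)$.

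\emph{Step 2: $t_*=T$.} Suppose that $t_*<T$. We claim that $E(t_*)\in\M$, $\D(E(t_*))\le\Lambda+1$ and $e(t_*)\le P(E(t_*))$. For $t_*=0$ this follows from \eqref{good}. Otherwise Step 1 and Lemma \ref{lem:comp} give $\D(E(t_*),e(t_*-))\le\Lambda+1$, and \eqref{good} applies again. Now \eqref{W2}, \eqref{hoelder} and Lemma \ref{lem:frechet} with $\sigma^2=\Lambda+2$ show that, for $t>t_*$ close to $t_*$,
\[
\frac12\int_{t_*}^t\big(\|\nabla\mu\|_2^2+D\big)\le P(E(t_*))-P(E(t))\le\sigma\int_{t_*}^t\|\nabla\mu\|_2\le\frac12\int_{t_*}^t\big(\|\nabla\mu\|_2^2+\sigma^2\big).
\]
So $\mathcal G$ meets $(t_*,t)$, a contradiction.

We can thus approach any $t\in(0,T)$ from both sides, and $t=0$ from the right, by times at which \eqref{Dbound} holds. Lemma \ref{lem:comp} and \eqref{good} show that the one-sided limits of $e$ equal $P(E(t))$. Therefore $e=P(E(\cdot))$ is continuous on $[0,T)$, $D$ is lower semicontinuous, and \eqref{Dbound} holds everywhere. By Lemmas \ref{lem:comp} and \ref{lem:obst}, $E(t)=E_{u(t)}$, where $u$ is continuous in $C^1$ and locally bounded in $W^2_4$. Applying what we have shown with an arbitrary initial time, we see that $D$ is right-continuous.

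\emph{Step 3: the solution is strong.} Now \eqref{key} holds for all $0\le t<t+s<T$, and $Q$ is bounded. Let $s\to0$ at a Lebesgue point $t$ of $\nabla\mu$. We find that $\nabla\mu(t)$ is the gradient of an optimal potential of $E(t)$. The additive constant is determined by testing \eqref{GT} as in the proof of Lemma \ref{lem:comp}, so it is measurable and locally bounded in time. In particular $D=\|\nabla\mu\|_2^2$ a.e., and $Q\le\bar D$.

We divide \eqref{key} by $s$ and integrate over $t\in(a,b)$, where $0\le a<b<T$. By right-continuity,
\[
\int_a^b\frac{\bar D-D(t)}s\,dt=\frac1{s^2}\int_0^s\Big(\int_b^{b+r}D-\int_a^{a+r}D\Big)dr\to\frac{D(b)-D(a)}2\quad\text{as }s\to0 .
\]
So the difference quotients of $u$ are bounded in $L_2(a,b;H^1(\Sigma))$, and in the limit
\begin{equation}\label{Dest}
D(b)+c\int_a^b\|\partial_tu\|_{H^1}^2\le D(a)+C\int_a^b(D+D^4).
\end{equation}
Thus \eqref{class} holds locally. Differentiating \eqref{W1} by means of \eqref{graph} gives \eqref{kin} for smooth $\zeta$, and then for all $\zeta$ by density.
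\end{proof}

Step 3 uses only the constants of Theorem \ref{thm:key}. We therefore have:

\begin{corollary}\label{cor:D}
Let a strong solution satisfy $E(t)=E_{u(t)}$ with $u(t)\in K_L$ for $t_0\le t<t_1$. Then \eqref{Dest} holds for all $t_0\le a<b<t_1$, with constants depending only on $\Omega$, the chart and $L$.
\end{corollary}

\begin{lemma}\label{lem:stab}
Let $u_1(t),u_2(t)\in K_L$ describe two strong solutions of equal volume in the same chart. Let $\delta=u_2-u_1$, $d=d(E_{u_1},E_{u_2})$, and let $q_2$ be the multiplier \eqref{obst} of the second solution. Then, almost everywhere,
\begin{gather}
\frac12(d^2)'+c\|\delta\|_{H^1}^2+\int_\Sigma q_2u_1\le C_0\|\delta\|_2^2+C\big(\|\partial_tu_1\|_2^3+\|\partial_tu_2\|_2^3\big)d^2,\label{stab}\\
\|\partial_tu_i\|_2^3\le C\|\nabla\mu_i\|_2^2\,\|\partial_tu_i\|_{H^1},\label{ut}
\end{gather}
with constants depending only on $\Omega$, the chart and $L$.
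\end{lemma}
\begin{proof}
By \eqref{W1}, $d^2$ is absolutely continuous and $\frac12(d^2)'=-\int(\chi_{u_1}-\chi_{u_2})(\mu_1-\mu_2)$. We add \eqref{basic} for $(u,v)=(u_1,u_2)$ and for $(u,v)=(u_2,u_1)$. By \eqref{R},
\[
\frac12(d^2)'+2c\|\delta\|_{H^1}^2+\int_\Sigma q_2u_1\le C_0\|\delta\|_2^2+([\mu_1]+[\mu_2])\|\delta\|_4^2 .
\]
By \eqref{kin} and Lemma \ref{lem:pot}, $[\mu_i]\le C\|\partial_tu_i\|_2$. Now \eqref{stab} follows from \eqref{int} and Young's inequality. For \eqref{ut}, apply \eqref{int} and \eqref{hoelder} to $u_i(t+s)-u_i(t)$ and let $s\to0$.
\end{proof}

We can now prove the first main result.

\begin{theorem}\label{thm:wp}
Let $n=2,3$, let $\Omega\subset\R^n$ be a bounded domain with smooth boundary, and let $E_0\in\M$. Then \eqref{MS} has a unique maximal strong solution $E(t)$, $0\le t<T_*$, where $T_*>0$. It has the following properties.
\begin{enumerate}\itemsep0pt
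\item Every weak solution with initial value $E_0$ coincides with it on $[0,T_*)$ and satisfies $e(t)=P(E(t))$ there.
\item If $T_*<\infty$, there is no sequence $t_j\uparrow T_*$ along which $\D(E(t_j))$ is bounded and $\partial E(t_j)$ converges in $C^1$ to the boundary of a regular set.
\item Let $E_0^j\subset\Omega$ be arbitrary sets with $E^j_0\to E_0$ in $L_1$ and $P(E_0^j)\to P(E_0)$, and let $E^j$ be global weak solutions with these initial values. Let $0<t_0<t_1<T_*$. Then $E^j$ is a strong solution on $[t_0,t_1)$ for large $j$, and $\partial E^j(t)\to\partial E(t)$ in $C^1$, uniformly on this interval.
\end{enumerate}
\end{theorem}
\begin{proof}
Take a global weak solution from Proposition \ref{prop:weak}. Let $[0,T_*)$ be the largest interval on which it is strong with $e=P(E(\cdot))$. Proposition \ref{prop:reg} with $E_*=E_0$ shows that $T_*>0$.

Let $(\tilde E,\tilde\mu,\tilde e)$ be a weak solution with the same initial value as a strong solution $E$. Suppose that sets and energies agree on $[0,t)$, where $t\ge0$ lies in both intervals of existence. Then $\tilde E(t)=E(t)$ and $\tilde e(t)=P(E(t))$, since $\tilde e$ is nonincreasing and $\tilde e\ge P(\tilde E(\cdot))$. By Proposition \ref{prop:reg}, both solutions are strong in a common chart on some interval $[t,t+T)$. By \eqref{int}, $C_0\|\delta\|_2^2\le c\|\delta\|_{H^1}^2+Cd^2$. By \eqref{ut}, $\|\partial_tu_i\|_2^3$ is locally integrable. So \eqref{stab} and Gronwall's lemma give $\tilde E=E$ on $[t,t+T)$. This proves uniqueness, maximality and the first property.

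If there were a sequence as in the second property, with limit set $E_*$, then Proposition \ref{prop:reg} would apply at $t_j$ for all large $j$ with the same $T$. This contradicts the definition of $T_*$.

For the third property, Proposition \ref{prop:weak} and uniqueness show that $E^j\to E$ and $e^j\to P(E(\cdot))$ locally uniformly on $[0,T_*)$. Here we use that the $e^j$ are monotone and the limit is continuous. Let $\Lambda:=1+2\sup_{[0,t_1]}D$, which is finite since $D$ is lower semicontinuous and equals $\|\nabla\mu\|_2^2$ a.e. On any fixed interval $(a,b)\subset(0,t_1)$,
\[
\int_a^bD^j\le2(e^j(a)-e^j(b))\to2\int_a^bD .
\]
So for large $j$ there is a time in $(a,b)$ at which $D^j\le\Lambda$. Given $t\in[t_0,t_1]$, choose $a<b<t$ close to $t$ and apply Proposition \ref{prop:reg} at that time with $E_*=E(t)$. For large $j$, the solution $E^j$ is then strong with $D^j\le\Lambda+1$ on a neighbourhood of $t$ which does not depend on $j$. A finite covering and Lemma \ref{lem:comp} finish the proof.
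\end{proof}

In particular, the minimizing movements of Appendix \ref{app:weak} converge on $[0,T_*)$ to the strong solution, without loss of area.

\section{Global Existence and Convergence to Equilibria}

In this section we use the chart with $\Sigma=\partial\Omega$ whose fibres are the normals of the wall, and with $z_\pm$ small constants of opposite sign. Then $u$ is the volume of the wetting phase per unit area of the wall, and $M:=\int_\Sigma u=|\Omega\setminus E_u|$. Since $F(x,0,p)=\sqrt{1+|p|^2}$, we have
\begin{equation}\label{Hexp}
H[u]=\Hw+a(x,u,\nabla u):\nabla^2u+b(x,u,\nabla u),
\end{equation}
where $a$ and $b$ are smooth, $a(x,0,0):\nabla^2=\Delta_\Sigma$ and $b(x,0,0)=0$. We need an elliptic estimate which involves neither $M$ nor the mean value of the potential.

\begin{lemma}\label{lem:thin}
There are $\eta,C>0$, depending only on $\Omega$, such that $\|u\|_{W^2_4}\le C(1+\D(E_u)^{1/2})$ whenever $E_u\in\M$ and $\|u\|_{C^1}\le\eta$.
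\end{lemma}
\begin{proof}
Let $\omega$ be an optimal potential, $\lambda$ its mean value, $W:=\{u>0\}$ and $f:=H[u]-\Hw$. By Lemma \ref{lem:obst} and the trace theorem, $f=(\lambda+g)\chi_W$ with $\|g\|_4\le C(1+\|\nabla\omega\|_2)$. Since $\Sigma$ is closed and $\nabla u=0$ outside $W$,
\begin{equation}\label{meanf}
\Big|\int_\Sigma f\Big|=\Big|\int_W\big(F_z(x,u,\nabla u)-F_z(x,0,0)\big)\Big|\le C\|u\|_{C^1}|W| .
\end{equation}
Hence $|\lambda||W|^{1/4}\le C+\|g\|_4$, and therefore $\|f\|_4\le C(1+\|\nabla\omega\|_2)$. By \eqref{Hexp} and the $L_4$-estimate for $\Delta_\Sigma$,
\[
\|u\|_{W^2_4}\le C\big(\|f\|_4+\eta\|u\|_{W^2_4}+\eta\big).
\]
The claim follows for small $\eta$.
\end{proof}

We fix $\eta$, small enough that all $u\ge0$ with $\|u\|_{C^1}\le2\eta$ lie in one set $K_L$. The embedding $W^2_4(\Sigma)\hookrightarrow C^1(\Sigma)$ is compact and $\|u\|_1=M$. So for every $\Lambda$ there is a function $\epsilon_\Lambda(M)$, tending to zero as $M\to0$, such that for $E_u\in\M$
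\begin{equation}\label{small}
\|u\|_{C^1}\le\eta,\quad\D(E_u)\le\Lambda+1\quad\Longrightarrow\quad\|u\|_{C^1}\le\epsilon_\Lambda(M).
\end{equation}

\begin{theorem}\label{thm:global}
For every $\Lambda>0$ there is $M_0>0$ with the following property. Let $E_{u_0}\in\M$ satisfy $\|u_0\|_{C^1}\le\eta$, $\D(E_{u_0})\le\Lambda$ and $M=\int_\Sigma u_0\le M_0$. Then $T_*=\infty$. The solution has the form $E_{u(t)}$, where $u(t)$ is bounded in $W^2_4$ and
\[
\|u(t)\|_{C^1}\le\epsilon_\Lambda(M),\qquad D(t)\le\Lambda+1,\qquad\int_0^\infty\big(D+\|\partial_tu\|_{H^1}^2\big)<\infty .
\]
In particular, the weak solution is unique for all time.
\end{theorem}
\begin{proof}
Let $T_1$ be the supremum of all $T<T_*$ such that $E(t)=E_{u(t)}$ satisfies the hypotheses of \eqref{small} on $[0,T]$. For $t<T_1$ we have
\[
\int_0^tD=P(E_{u_0})-P(E_{u(t)})\le C\epsilon_\Lambda(M).
\]
By Corollary \ref{cor:D},
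\[
D(t)+c\int_0^t\|\partial_tu\|_{H^1}^2\le\Lambda+C(\Lambda+2)^3\epsilon_\Lambda(M).
\]
For small $M_0$ we therefore have $D\le\Lambda+1/2$ and $\|u\|_{C^1}\le\eta/2$, both at $t=0$ and on $[0,T_1)$.

Suppose that $T_1<\infty$. By Lemma \ref{lem:thin} and the second property in Theorem \ref{thm:wp}, $T_1<T_*$. The two improved bounds hold at $T_1$, since $D$ is lower semicontinuous and $\partial E(t)$ is continuous in $C^1$. As $D$ is right-continuous, the hypotheses of \eqref{small} hold beyond $T_1$. This is a contradiction.
\end{proof}

\begin{remark}\label{rem:data}
For small $\varepsilon$ the theorem applies to $u_0=\varepsilon\psi$, where $\psi\ge0$ is any nonzero smooth function. So the dry set may be any proper closed subset of the wall. It also applies to drops $u_0=\varepsilon(\psi_+)^2\not\equiv0$ with smooth $\psi$, whose curvature jumps at the contact line. Indeed, $H[\varepsilon\psi^2]\ge\Hw$ on $\{\psi=0\}$. Hence the function which equals $H[\varepsilon\psi^2]$ on $\{\psi\ge0\}$ and $\max\{H[\varepsilon\psi^2],\Hw\}$ elsewhere is Lipschitz, uniformly for small $\varepsilon$, and it extends to a potential.
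\end{remark}

A set $E\in\M$ is an \emph{equilibrium} if $\D(E)=0$, that is, if it has a constant potential. Let $H_{\max}:=\max\Hw$ and $\mathcal S:=\{\Hw=H_{\max}\}$. For fixed smooth $\varphi$ we have $\int\varphi H[u]\to\int\varphi\Hw$ as $\|u\|_{C^1}\to0$. Taking $\varphi\ge0$ concentrated near $\mathcal S$ and using \eqref{obst}, we see that every potential $\omega$ of $E_u$ satisfies
\begin{equation}\label{supmu}
\operatorname{ess\,sup}\omega|_u\ge H_{\max}-o(1)\qquad\text{as }\|u\|_{C^1}\to0 .
\end{equation}

\begin{theorem}\label{thm:conv}
Assume $\Ha(\mathcal S)=0$. For every sufficiently small $M>0$ there is exactly one equilibrium $E_{u_M}$ with $\|u_M\|_{C^1}\le\eta$ and $\int_\Sigma u_M=M$. There is $\gamma=\gamma(\Omega)>0$ such that, after decreasing $M_0$, every solution from Theorem \ref{thm:global} satisfies
\[
\|u(t)-u_M\|_{C^1(\Sigma)}\le Ce^{-\gamma t},\qquad t\ge0 .
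\]
\end{theorem}
By Alexandrov's theorem, the assumption holds whenever $\partial\Omega$ is connected, real analytic and not a sphere.
\begin{proof}
Take a solution from Theorem \ref{thm:global} with volume $M$, for example the one with constant $u_0$. There are $t_j\to\infty$ such that $D(t_j)\to0$ and $u(t_j)$ converges in $C^1$. The limit $u_M$ is an equilibrium by Lemma \ref{lem:comp}, and $\|u_M\|_{C^1}\to0$ as $M\to0$. By \eqref{supmu}, its potential $\lambda$ satisfies $\lambda\ge H_{\max}-o(1)$.

Given $\kappa>0$, let
\[
Y:=\{u_M=0\}\cap\{\Hw\le H_{\max}-2\kappa\}.
\]
For small $M$ the multiplier of $u_M$ satisfies $q_M=\lambda-\Hw\ge\kappa$ on $Y$. The function $f=(\lambda-\Hw)\chi_{\{u_M>0\}}$ is bounded below by $-o(1)$, and its integral is $o(1)$ by \eqref{meanf}. On $\{u_M>0\}\cap\{\Hw\le H_{\max}-2\kappa\}$ we have $f\ge\kappa$, so the measure of this set tends to zero. Since $\mathcal S$ is a null set, $|\Sigma\setminus Y|$ becomes as small as we like if we choose first $\kappa$ and then $M$ small.

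We apply Lemma \ref{lem:stab} with $u_1=u$ and $u_2=u_M$. On $Y$ we have $|\delta|=u$. If $C_0\epsilon_\Lambda(M)\le\kappa$ and $|\Sigma\setminus Y|$ is small, then
\[
C_0\|\delta\|_2^2\le\kappa\int_Yu+C_0|\Sigma\setminus Y|^{1/2}\|\delta\|_4^2\le\int_\Sigma q_Mu+\frac c2\|\delta\|_{H^1}^2 .
\]
Since $d\le C\|\delta\|_2$, we obtain
\[
(d^2)'+c'd^2\le C\|\partial_tu\|_2^3\,d^2
\]
with $c'=c'(\Omega)>0$. By \eqref{ut} and Theorem \ref{thm:global}, $\|\partial_tu\|_2^3$ is integrable on $(0,\infty)$. So $d$ decays exponentially. By \eqref{int} and interpolation with the $W^2_4$-bound, so does $\|\delta\|_{C^1}$. Taking for $u$ a second equilibrium proves uniqueness.
\end{proof}

Finally we show that the topology of these solutions does change.

\begin{theorem}\label{thm:top}
Let $U\subset\partial\Omega$ be an open neighbourhood of $\mathcal S$. If $M_0=M_0(\Lambda,U)$ is small, then every solution from Theorem \ref{thm:global} satisfies $u(t)=0$ on $\partial\Omega\setminus U$ for all $t$ outside a set of finite measure.
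\end{theorem}
\begin{proof}
Choose small $\kappa,r>0$ such that $\Hw\le H_{\max}-4\kappa$ on the geodesic ball $B_r(x_0)$ for every $x_0\in\Sigma\setminus U$. The right hand side of \eqref{kin} is a functional on $W^1_{4/3}(\Omega)$ of norm at most $C\|\partial_tu\|_4$. The $L_4$-theory of the weak Neumann problem \cite{SS} therefore gives $\|\nabla\mu\|_4\le C\|\partial_tu\|_4$. Since $4>n$,
\[
\operatorname{osc}_\Omega\mu(t)\le C\|\partial_tu(t)\|_{H^1}.
\]
By Theorem \ref{thm:global} this is at most $\kappa$ outside a set of times of finite measure. At almost all remaining times $\mu\ge H_{\max}-2\kappa$ by \eqref{supmu}, if $M_0$ is small. Then \eqref{obst} and \eqref{Hexp} give
\[
a:\nabla^2u\ge\kappa\qquad\text{on }O:=\{u>0\}\cap B_r(x_0).
\]
Hence $w:=u-c\kappa\dist(\cdot,x_0)^2$ satisfies $a:\nabla^2w\ge0$ on $O$ for some $c=c(\Omega)>0$. If $\epsilon_\Lambda(M)\le c\kappa r^2$, then $w\le0$ on $\partial O$. The maximum principle for strong solutions \cite[9.1]{GT} gives $w\le0$ on $O$, and so $u(x_0)=0$.
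\end{proof}

\begin{remark}\label{rem:top}
Let $\Omega$ be bounded by a non-circular ellipse or by a prolate spheroid. Then $\mathcal S$ consists of the two tips. By uniqueness, $u_M$ is invariant under the reflection which exchanges them. Let $u_0$ be a small positive constant, so that the initial interface is closed, connected and disjoint from the wall. By Theorems \ref{thm:conv} and \ref{thm:top}, at all times outside a set of finite measure the wetted region is contained in two small caps around the tips and meets both. Thus the film ruptures and breaks up into separate drops, while the solution stays strong and unique.
\end{remark}

\appendix
\section{Auxiliary Results of Elliptic Type}\label{app:ell}

\subsection{The First Variation}
The density estimate in the following proof is Sch\"atzle's argument \cite{Sch}, with an additional term from the wall.

\begin{proof}[Proof of Lemma \ref{lem:fv}]
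The difference of the two sides of \eqref{GT} is linear in $B$ and vanishes on tangential fields. So it is a positive functional of $-B\cdot\nw$, and
\begin{equation}\label{react}
\delta\V(B)=\int_E\div(\omega B)-\int_{\partial\Omega}B\cdot\nw\,d\pi
\end{equation}
for a Radon measure $\pi\ge0$ on $\partial\Omega$.

Let $\rho$ be the signed distance to $\partial\Omega$, positive in $\Omega$. Let $\beta$ be smooth and nonincreasing, with $\beta=1$ on $(-\infty,1/2]$ and $\beta=0$ on $[1,\infty)$. For $0\le\varphi\in C^1(\R^n)$ we use a field $B$ which equals $\varphi\,\beta(\rho/\varepsilon)\nabla\rho$ on $\overline\Omega$. The term in $\delta\V(B)$ which contains $\beta'$ is nonpositive. On $\partial\Omega$ the tangent planes of $\V$ and of $\partial\Omega$ agree $\|\V\|$-a.e. Hence
\[
\limsup_{\varepsilon\to0}\delta\V(B)\le-\int_{\partial\Omega}\varphi\Hw\,d\|\V\|,\qquad
\lim_{\varepsilon\to0}\int_E\div(\omega B)=-\int_{\partial^*E\cap\partial\Omega}\varphi\omega\,d\Ha .
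\]
The second limit holds for smooth $\omega$ by the Gauss-Green formula. It extends to $H^1(\Omega)$, since these functionals of $\omega$ are uniformly bounded by the trace inequality on parallel surfaces. Therefore
\begin{equation}\label{pi}
\pi\le|\omega|\,\Ha\llcorner(\partial^*E\cap\partial\Omega)+C\|\V\|\llcorner\partial\Omega .
\end{equation}

Fix $x\in\R^n$. For $0<r\le1$ let $B(y)=\beta(|y-x|/r)(y-x)$ and $m(r):=\int\beta(|y-x|/r)\,d\|\V\|(y)$. Then $\delta\V(B)\ge(n-1)m-rm'$. We use \eqref{react}, \eqref{pi} and the bounds for $\omega$ in $L_6(\Omega)$ and $L_4(\partial\Omega)$. Since $n\le3$,
\[
\delta\V(B)\le CN\big(r^{5n/6}+r^{1+n/2}+r^{1+3(n-1)/4}\big)+Crm\le CNr^{n-1/2}+Crm .
\]
Thus $(e^{Cr}r^{1-n}m)'\ge-CNr^{-1/2}$, and $\|\V\|(B_r(x))\le C(N)r^{n-1}$ for all balls.

For a measure with this growth, $\int|f|\,d\|\V\|\le C(N)\|\nabla f\|_{L_1(\R^n)}$ for all $f\in C_c^1(\R^n)$, by Meyers and Ziemer \cite{MZ}. Taking $f=\zeta^4$ shows that $H^1$ has a bounded trace operator into $L_4(\|\V\|)$. By density, $\int_E\div(\omega B)=\int_{\partial^*E}\omega B\cdot\nu\,d\Ha$. The lemma follows from \eqref{react} and \eqref{pi}.
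\end{proof}

\subsection{Single Layer Potentials near the Wall}
For a closed Lipschitz hypersurface $\Gamma$ and a fixed aperture $A$ let
\[
\mathcal N_\Gamma w(y):=\sup\{|w(y')|:\ y'\notin\Gamma,\ |y'-y|\le A\dist(y',\Gamma)\},\qquad y\in\Gamma .
\]
We use two known facts, which hold for every $A$. If $U_1$ is the Newtonian single layer potential of $g\in L_2(\Gamma)$, then $\|\mathcal N_\Gamma\nabla U_1\|_2\le C\|g\|_2$, where $C$ depends only on $A$ and the Lipschitz character of $\Gamma$ \cite{CMM,Ve}. If $U_2\in H^1(\Omega)$ is harmonic with Neumann data $g\in L_2(\partial\Omega)$, then $\|\mathcal N_{\partial\Omega}\nabla U_2\|_2\le C\|g\|_2$, the supremum being taken over $y'\in\Omega$ \cite{JK}.

\begin{proof}[Proof of Lemma \ref{lem:pot}]
Assume first that $u>0$ on $\Sigma$. Let $U_1$ be the Newtonian potential of the measure $\zeta\mapsto\int_\Sigma f\,\zeta|_u$ on $\Gamma=\partial E_u$. The Lipschitz character of $\Gamma$ is controlled by $L$ and the chart, and $\dist(X(x,z),\Gamma)\ge c|z-u(x)|$. So the fibres lie in nontangential regions, and
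\[
M_1(x):=\sup_{z\ne u(x)}|\nabla U_1(X(x,z))|\qquad\text{satisfies}\qquad\|M_1\|_2\le C\|f\|_2 .
\]
On $\partial\Omega\cap X(Z)=X(\{z=0\})$ we have $|\nabla U_1|\le M_1$. The rest of $\partial\Omega$ has distance at least $c$ from $\Gamma$. Hence the harmonic function $U_2:=S_uf-U_1$ has Neumann data of $L_2$-norm at most $C\|f\|_2$.

For the points $(x,z)$ in the definition of $[\cdot]$ we have $\dist(X(x,z),\partial\Omega)\ge cz$. If $z_-(x)\le0$, it follows that $|\nabla U_2(X(x,z))|\le\mathcal N_{\partial\Omega}\nabla U_2(X(x,0))$. If $z_-(x)>0$, then $z\ge1/L$, and interior estimates give $|\nabla U_2(X(x,z))|\le C\|f\|_2$. This proves the estimate.

For general $u\in K_L$ we apply this to $u+\varepsilon\in K_{2L}$. As $\varepsilon\to0$, $S_{u+\varepsilon}f\rightharpoonup S_uf$ in $H^1(\Omega)$, and $[\cdot]$ is weakly lower semicontinuous.
\end{proof}

\section{Existence of Weak Solutions}\label{app:weak}

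We use the scheme of \cite{LS} with De Giorgi's interpolation, as in \cite{HS}.

\begin{proof}[Proof of Proposition \ref{prop:weak}]
We begin with the second statement. By \eqref{hoelder} and the perimeter bound, a subsequence of $E^j$ converges locally uniformly in $d$. We may assume that $\nabla\mu^j$ converges weakly in $L_2$ and, by Helly's theorem, that $e^j$ converges pointwise. Equation \eqref{W1} passes to the limit. So does \eqref{W2}, by Lemma \ref{lem:comp} and Fatou's lemma.

For existence, let $G\subset\Omega$ have finite perimeter and volume $|E_0|$. For $r>0$ let $G_r$ minimize $P+d(\cdot,G)^2/(2r)$ among the subsets of $\Omega$ with this volume. By \cite[Lemma 3.1.2, Theorem 3.1.4]{AGS}, $P(G_r)\le P(G)$ is nonincreasing in $r$, $d(G_r,G)$ is nondecreasing in $r$, and for $\tau>0$
\begin{equation}\label{DG}
P(G_\tau)+\frac{d(G_\tau,G)^2}{2\tau}+\int_0^\tau\frac{d(G_r,G)^2}{2r^2}\,dr=P(G).
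\end{equation}
Let $\varphi_r$ solve the Neumann problem $-\Delta\varphi_r=\chi_{G_r}-\chi_G$. If $B\cdot\nw\le0$, the forward flow of $B$ maps $\overline\Omega$ into itself. We restore the volume by the flow of a fixed field $B_0\in C_c^\infty(\Omega;\R^n)$ with $\int_{G_r}\div B_0=1$. In time $s$ these deformations move $G_r$ by $O(s)$ in the metric $d$. Differentiating at $s=0$, we find that $\lambda-\varphi_r/r$ is a potential of $G_r$ for some $\lambda\in\R$. Hence $\D(G_r)\le d(G_r,G)^2/r^2$.

Define $E^\tau(0):=E_0$. Given $G=E^\tau(k\tau)$, set $E^\tau(k\tau+r):=G_r$ and $\mu^\tau(k\tau+r):=-\varphi_\tau/\tau$ for $0<r\le\tau$. The function $e^\tau:=P(E^\tau(\cdot))$ is nonincreasing. By construction and by \eqref{DG}, conditions \eqref{W1} and \eqref{W2} hold for $t,t'\in\tau\mathbb N_0$, and $d(G_r,G)^2\le2\tau P(E_0)$. The compactness argument above therefore applies as $\tau\to0$. The limit satisfies \eqref{W1}. It satisfies \eqref{W2} whenever each of $t,t'$ is zero or a point of continuity of $e$. If we choose $e$ right-continuous on $(0,\infty)$, then \eqref{W2} holds for all times.
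\end{proof}

\end{document}
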